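# Quadratic convergence on degenerate semidefinite programs, down to the unit roundoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time interior-point method that converges Q-quadratically on every semidefinite program that has a central path. We assume neither strict complementarity, nor nondegeneracy, nor uniqueness, nor a second-order condition, and each iteration costs polynomially many operations. In floating-point arithmetic with unit roundoff $u$, quadratic convergence persists until the gap is $O(u)$, and the method returns a point within $O(u)$ of the optimal set. The proof rests on a structure theorem: at its solution, every such program is a perturbation of a weighted-homogeneous program, in coordinates that form a *regular* zero of a polynomial-size cubic system. A second method converges Q-superlinearly for every self-concordant barrier definable in an o-minimal structure.

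## 1. Introduction

Wright [25] showed that ill-conditioning does not spoil the fast local convergence of interior-point methods for nonlinear programming. In floating-point arithmetic, one step takes the distance to the solution set from $O(\mu)$ to $O(\mu^2+u)$, where $\mu$ is the duality measure. He allowed dependent constraint gradients, but required strict complementarity and second-order sufficiency. We show that for semidefinite programming (SDP) this behaviour can be achieved without either hypothesis.

### 1.1 Previous results

Without strict complementarity, the usual predictors converge only linearly, even for monotone linear complementarity problems [16]. For those problems the central path is analytic in $\sqrt\mu$, and higher-order predictors restore superlinear convergence [22].

The classical superlinear results for SDP all assume strict complementarity [1, 11, 13, 20]. For more general cones, Nesterov and Tunçel [18] assume a sharp optimum, a further boundedness condition, and a barrier of negative curvature.

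For SDP without strict complementarity, with $m$ variables and $n\times n$ matrices, the following is known.

- The central path is analytic in $\mu^{1/\rho}$ for some $\rho\le 2^{O(m^2+n^2m+n^4)}$ (Basu and Mohammad-Nezhad [2]). Homotopy endgames exploit such expansions [7].
- Mohammad-Nezhad, Sampourmahani and Terlaky [14] recently obtained Q-order $(p+1)/\rho$ from a predictor of order $p\ge\rho$. Their theorem assumes a "uniform predictor regularity" condition and needs a valid $\rho$ as input. Since $\rho$ can be exponential in $n$, so can the work per iteration.
- Iterative refinement converges quadratically in its outer iterations [15], but each of them calls an SDP solver.
- The distance to the optimal set can be of order (backward error)$^{2^{-d}}$, where $d$ is the singularity degree (Sturm [23]). Pataki [19] documents large discrepancies of this kind in practice.

For a rounding-error analysis of second-order conic feasibility problems, see [4].

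### 1.2 Results

Consider
$$\min\ c^Tx\quad\text{subject to}\quad S(x):=A_0+\mathcal Ax\succeq0,\qquad \mathcal Ax=\sum_{k=1}^m x_kA_k, \tag{1}$$
with symmetric $n\times n$ matrices, $n\ge2$, and $c\ne0$. An *instance* is a strictly feasible problem (1) whose optimal set $\mathcal X^*$ is nonempty and bounded. This is the usual condition for the central path to exist. It makes $A_1,\dots,A_m$ linearly independent, so $m\le n^2$.

Put $F=-\log\det S$, $H=\nabla^2F$, $\|h\|_x=(h^TH(x)h)^{1/2}$ and $f_\mu(x)=c^Tx/\mu+F(x)$. Let $z(\mu)$ minimize $f_\mu$. The Newton decrement is $\lambda_\mu(x)=|H(x)^{-1/2}\nabla f_\mu(x)|$, and $\operatorname{gap}(x)$ is $c^Tx$ minus the optimal value.

As usual, we are given a point near the central path. After translating $x$ and scaling $c$, we assume $\lambda_1(0)\le1/20$. The self-dual embedding [5] turns any SDP into an instance with such a point.

We write $a\asymp b$ if $a/C\le b\le Ca$ for a constant $C$, using the Loewner order for matrices.

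**Theorem 1 (exact arithmetic).** On every instance, Algorithm Q of Section 4 with tolerance $\varepsilon\in[0,1/2]$ generates strictly feasible points $x_t$ with $\lambda_{\mu_t}(x_t)\le1/20$. Hence $\operatorname{gap}(x_t)\le2n\mu_t$ and $\operatorname{gap}(x_t)\asymp\mu_t$.

**(a)** Each iteration takes $n^{O(1)}$ operations. If $\varepsilon>0$, the algorithm reaches $\mu=\varepsilon$ in $O(\sqrt n\log(1/\varepsilon))$ iterations. The constants in these two bounds are absolute.

**(b)** There is $\bar\mu>0$, depending only on the instance, such that $\mu_t\le\bar\mu$ implies $\mu_{t+1}=\max\{\mu_t^2,\varepsilon\}$. For $\varepsilon=0$, the gap therefore converges Q-quadratically.

The operations are arithmetic, comparisons, square roots, and $O(m+n)$ scalar logarithms and powers per iteration.

The algorithm also computes an estimate $\bar x_t$ of an optimal point. For the next theorem we use the standard floating-point model [8], with the data rounded on input and elementary functions accurate to relative error $O(u)$. Let $\chi\ge1$ satisfy $\|A_0^{\pm1}\|\le\chi$ and $|h|/\chi\le\|\mathcal Ah\|_F\le\chi|h|$ for all $h$. This measures conditioning at the starting point only.

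**Theorem 2 (floating-point arithmetic).**

**(a)** There is $\kappa=(n\chi)^{O(1)}$ such that, if $\varepsilon\ge\kappa u$, all assertions of Theorem 1 other than (b) hold for the computed iterates.

**(b)** There are $\bar\mu,C>0$, depending only on the instance and $\chi$, such that if $\varepsilon\ge Cu$ and $\mu_t\le\bar\mu$, then
$$\mu_{t+1}=\max\{\operatorname{fl}(\mu_t^2),\varepsilon\},\qquad \operatorname{dist}(\bar x_t,\mathcal X^*)\le C(\mu_t^4+u).$$

Thus, for a fixed instance, as $u\to0$ with $\varepsilon=Cu$, the method stops after at most $\log_2\log_2(1/u)+O(1)$ iterations. It returns a strictly feasible point with gap $O(u)$, and an estimate with forward error $O(u)$, whatever the singularity degree.

The structure theorem behind these results is Theorem 3 in Section 3. It also lowers the bound of [2] to $\rho\le8^{n/2}$.

**Example.** Minimize $x_1$ subject to $x_k\ge x_{k+1}^2$ for $k<m$, an instance with $n=2(m-1)$. By homogeneity, $z_k(\mu)=z_k(1)\mu^{2^{1-k}}$, and $z_k(1)>0$ for $k<m$. So $\rho\ge2^{n/2-1}$, and our bound on $\rho$ is sharp up to the constant in the exponent. Changing the objective to $x_1-ux_m$ moves the solution by about $u^{1/(2^{m-1}-1)}$. Backward stability alone therefore cannot give Theorem 2(b), and its constants must depend on the instance.

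Section 7 treats general convex programs. Theorem 4 there gives Q-superlinear convergence for every definable self-concordant barrier. For SDP it also gives a bound of $n^{O(m)}\log\log(1/\varepsilon)$ Newton systems that is independent of the data.

**Scope.** All our results concern convex problems, so they do not contain Wright's theorem for nonconvex ones. We do not bound $\bar\mu$, and we make no claim about practical speed.

**Sources of ideas.** The principle that a singular problem can become well conditioned once its structure is imposed is Kahan's [9]. It also underlies deflation [12], where the system may double in size at each stage. Grouping variables by scale recalls Vavasis and Ye [24]. Weights, flags and limits under one-parameter groups are standard in invariant theory [10]. A different normal form for degenerate SDPs appears in [19].

## 2. Preliminaries

In this section $F$ is any $\nu$-self-concordant barrier, $\nu\ge1$, on an open convex set $\mathcal D\subset\mathbb R^m$. We minimize $c^Tx$, $c\neq0$, over $\overline{\mathcal D}$, and the optimal set is nonempty and bounded. For (1), $\nu=n$.

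We use the following standard facts [17, Chapter 4], in which $r=\|y-x\|_x$.

- **(F1)** If $r<1$, then $y\in\mathcal D$, $(1-r)\|h\|_x\le\|h\|_y\le\|h\|_x/(1-r)$, and $\lambda_\mu(y)\le\lambda_\mu(x)/(1-r)+r/(1-r)^2$.
- **(F2)** For $x,y\in\mathcal D$, $(\nabla F(y)-\nabla F(x))^T(y-x)\ge r^2/(1+r)$ and $\nabla F(x)^T(y-x)\le\nu$.
- **(F3)** If $\lambda=\lambda_\mu(x)<1$, then $\|x-z(\mu)\|_x\le\lambda/(1-\lambda)$. The Newton iterate $x^+$ for $f_\mu$ satisfies $\lambda_\mu(x^+)\le\lambda^2/(1-\lambda)^2$.
- **(F4)** $\operatorname{gap}(z(\mu))$ is nondecreasing in $\mu$ and at most $\nu\mu$. For $\theta\ge0$, $\lambda_{\mu/(1+\theta)}(x)\le(1+\theta)\lambda_\mu(x)+\theta\sqrt\nu$.

Inequalities like the following appear in [18].

**Lemma 1.** Let $\mu'\le\mu$, $z=z(\mu)$ and $z'=z(\mu')$. Then, for all $h$,
$$\|z'-z\|_z\le4\nu,\qquad \|h\|_z\le4\nu\|h\|_{z'},\qquad \|h\|_{z'}\le5\nu\frac{\mu}{\mu'}\|h\|_z .$$

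*Proof.* Let $p\in\mathcal D$, $r=\|p-z\|_z$ and $q=(p+z)/2$. By (F2), $(\nabla F(q)-\nabla F(z))^T(p-z)\ge r^2/(2+r)\ge r-2$ and $\nabla F(q)^T(p-z)\le2\nu$. Since $\nabla F(z)=-c/\mu$,
$$\|p-z\|_z\le4\nu+c^T(p-z)/\mu. \tag{2}$$
Taking $p=z'$ gives the first claim. For the second, let $\|h\|_{z'}<1$ and add (2) for $p=z'\pm h$.

For the third, let $\|h\|_z<1$ and $\theta=\mu'/\mu$. Apply (2) at $(z',\mu')$ to $p=z'+\theta(z\pm h-z')$ and add. This gives $2\theta\|h\|_{z'}\le8\nu+2c^T(z-z')/\mu\le10\nu$. ∎

Suppose $\mu\le1$ and $\lambda_\mu(x)\le1/10$. Then $\|x-z(\mu)\|_{z(\mu)}\le1/8$, and the dual norm of $c$ at $z(\mu)$ is at most $\sqrt\nu\mu$. Hence $\operatorname{gap}(x)\le2\nu\mu$. By (F1), $\operatorname{gap}(x)$ is at least the dual norm of $c$ at $x$, which by Lemma 1 is at least a constant times $\mu$. So $\operatorname{gap}(x)\asymp\mu$.

For (1) we have $\|h\|_x=\|S(x)^{-1/2}(\mathcal Ah)S(x)^{-1/2}\|_F$. Therefore $(1-r)S(x)\preceq S(y)\preceq(1+r)S(x)$ when $r=\|y-x\|_x$. Also, for feasible $y$, stationarity of $z(\mu)$ gives
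$$\operatorname{tr}\big(S(z(\mu))^{-1}S(y)\big)=n+c^T(y-z(\mu))/\mu\le n+\operatorname{gap}(y)/\mu. \tag{3}$$

## 3. The structure theorem

### 3.1 Frames and weights

A *datum* is a tuple $\mathbf d=(A_0,\dots,A_m,c)$. It is *regular* if its function $f_1(v)=c^Tv-\log\det S(v)$ has a minimizer with positive definite Hessian. By the implicit function theorem, regular data form an open set on which the minimizer is analytic. Write $\lambda(\mathbf d,v)$ for the Newton decrement of this function at $v$.

A *frame* is a triple $g=(p,B,Q)\in\mathbb R^m\times GL_m\times GL_n$. We identify it with the block-diagonal matrix with blocks $\left(\begin{smallmatrix}1&0\\p&B\end{smallmatrix}\right)$ and $Q$. Substituting $x=p+Bv$ and applying the congruence $Q$ gives the datum
$$\mathbf d\cdot g=\big(Q^TS(p)Q,\ Q^T(\mathcal ABe_1)Q,\ \dots,\ Q^T(\mathcal ABe_m)Q,\ B^Tc\big).$$
This is linear in $\mathbf d$, and $(\mathbf d\cdot g)\cdot h=\mathbf d\cdot(gh)$.

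Given $\alpha\in\mathbb R^n$ and $\beta\in\mathbb R^m$, put $\beta_0=0$. Assign *weights* to the entries of data and frames as follows.

| entry | $(A_k)_{ij}$ | $c_k$ | $p_l$ | $B_{lk}$ | $Q_{li}$ |
|---|---|---|---|---|---|
| weight | $\beta_k-\alpha_i-\alpha_j$ | $\beta_k-1$ | $-\beta_l$ | $\beta_k-\beta_l$ | $\alpha_l-\alpha_i$ |

Let $\sigma_\mu$ multiply each entry by $\mu^{\text{weight}}$, and write $\mu^\beta=\operatorname{diag}(\mu^{\beta_k})$. On frames, $\sigma_\mu$ is conjugation by the frame $(0,\mu^\beta,\mu^{-\alpha})$. On data, it is the action of that frame followed by division of $c$ by $\mu$. Hence
$$\sigma_\mu(\mathbf d\cdot g)=\sigma_\mu\mathbf d\cdot\sigma_\mu g. \tag{4}$$
By affine invariance of the decrement,
$$\lambda_\mu(p+B\mu^\beta v)=\lambda\big(\sigma_\mu(\mathbf d\cdot g),v\big). \tag{5}$$

Let $\mathcal P$ be the set of frames whose negative-weight entries vanish. Equivalently, $h\in\mathcal P$ if $\sigma_\mu h$ converges as $\mu\to0$. The limit has determinant $\det h$, so it is a frame, and $\mathcal P$ is a group.

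Let $\mathfrak n$ be the space of matrices supported on the negative-weight positions of a frame. Weights add under multiplication, so $\mathfrak n$ is closed under products and its elements are nilpotent. For the datum $\mathbf d$ of our instance and a frame $g$, define
$$r_g(\xi)=\text{the vector of negative-weight entries of }\mathbf d\cdot\big(g(I+\xi)\big),\qquad\xi\in\mathfrak n .$$
This is a system of $O(mn^2)$ polynomials of degree at most three in $O(m^2+n^2)$ unknowns.

**Theorem 3.** For every instance there are nondecreasing vectors $\alpha\in[0,\frac12]^n$ and $\beta\in[0,1]^m$, and a frame $g_*=(x^*,B_*,Q_*)$ with $x^*=\lim_{\mu\to0}z(\mu)$, such that:

**(a)** As $\mu\to0$, $B_*^TH(z(\mu))B_*\asymp\mu^{-2\beta}$ and $Q_*^TS(z(\mu))Q_*\asymp\mu^{2\alpha}$.

**(b)** For every $g\in g_*\mathcal P$ we have $r_g(0)=0$, and the weight-zero part $\lim_{\mu\to0}\sigma_\mu(\mathbf d\cdot g)$ is regular.

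**(c)** For every $g\in g_*\mathcal P$, the Jacobian $r_g'(0)$ is injective.

**(d)** There is a positive integer $\rho\le8^{n/2}$ such that $\rho\alpha$ and $\rho\beta$ are integral. The path $s\mapsto z(s^\rho)$ extends analytically to $s=0$.

### 3.2 Proof of Theorem 3

The eigenvectors of $H$ and $S$ rotate along the path. The next lemma shows that fixed bases nevertheless suffice.

**Lemma 2.** Let $P(\mu)$ be a semialgebraic family of positive definite matrices with $P(\mu/2)\asymp P(\mu)$ as $\mu\to0$. Then $B^TP(\mu)B\asymp\mu^{2a}$ for some constant invertible $B$ and some rational vector $a$.

*Proof.* Let $P=R^TR$ be the Cholesky factorization. The entries of $R$ and $R^{-1}$ are semialgebraic, so they have convergent Puiseux expansions at $0$. Write $R(\mu)^{-1}=\sum_q\mu^qC_q$. By hypothesis, for each fixed integer $l\ge0$,
$$R(\mu)R(2^{-l}\mu)^{-1}=\sum_q2^{-lq}\,\mu^qR(\mu)C_q$$
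is bounded as $\mu\to0$.

Choose $q_0$ with $R(\mu)=O(\mu^{-q_0})$. The terms with $q\ge q_0$ are bounded, both individually and in sum. Finitely many terms remain, and their numbers $2^{-q}$ are distinct. Inverting a Vandermonde matrix shows that every $\mu^qR(\mu)C_q$ is bounded.

The subspaces $V_s=\{h:R(\mu)h=O(\mu^s)\}$ are nested. Choose a basis $B=(b_i)$ such that each $V_s$ is spanned by the $b_i$ it contains. Define $a_i$ by $|R(\mu)b_i|\asymp\mu^{a_i}$. Then $RB\mu^{-a}$ is bounded.

The columns of $C_q$ lie in $V_{-q}$, so row $i$ of $B^{-1}C_q$ vanishes unless $a_i+q\ge0$. Hence the inverse $\mu^aB^{-1}R^{-1}$ is bounded too. ∎

**Proof of (a).** The path $z(\mu)$ is semialgebraic and bounded near $0$, so it converges to an optimal point $x^*$. By Lemma 1 and (3), both $H(z(\mu))$ and $S(z(\mu))$ satisfy the hypothesis of Lemma 2. This gives $B_*,\beta,Q_*,\alpha$, and we sort the columns.

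The same inequalities, comparing $\mu$ with $1$, give $I/C\preceq H(z(\mu))\preceq C\mu^{-2}I$ and $\mu I/C\preceq S(z(\mu))\preceq CI$. These yield the stated ranges of $\beta$ and $\alpha$.

**Proof of (b).** Write $\sigma_\mu(\mathbf d\cdot g_*)=(\tilde A_0,\dots,\tilde A_m,\tilde c)$. The minimizer for this datum is
$$v(\mu)=\mu^{-\beta}B_*^{-1}(z(\mu)-x^*).$$
It is bounded by (a), because Lemma 1 gives $\|x^*-z(\mu)\|_{z(\mu)}\le4n$. Also by (a), the slack matrix $\tilde S$ and the Hessian $\tilde H$ at $v(\mu)$ satisfy $\tilde S\asymp I$ and $\tilde H\asymp I$.

Since $\tilde H_{kk}=\|\tilde S^{-1/2}\tilde A_k\tilde S^{-1/2}\|_F^2$, each $\tilde A_k$ with $k\ge1$ is bounded. So are $\tilde A_0=\tilde S-\sum_k v_k\tilde A_k$ and $\tilde c_k=\operatorname{tr}(\tilde S^{-1}\tilde A_k)$.

Every entry is a constant times $\mu^{\text{weight}}$. Hence the negative-weight entries vanish, and $\sigma_\mu(\mathbf d\cdot g_*)$ converges to its weight-zero part $\mathbf d_*$. Any limit point of $v(\mu)$ is a stationary point for $\mathbf d_*$ with positive definite slack and Hessian. So $\mathbf d_*$ is regular.

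For $g=g_*h$ with $h\in\mathcal P$, (4) gives $\sigma_\mu(\mathbf d\cdot g)\to\mathbf d_*\cdot\lim\sigma_\mu h$, which is again regular.

**Proof of (c).** We first show:

> The frames that fix a regular datum form a bounded set. (6)

Suppose $(p,B,Q)$ fixes a regular datum. Then $v\mapsto p+Bv$ preserves its function $f_1$ up to an additive constant, and so fixes the unique minimizer $v_0$. Therefore $B^TH(v_0)B=H(v_0)$, $Q^TS(v_0)Q=S(v_0)$ and $p=v_0-Bv_0$. This proves (6).

For a datum $\mathbf e$, let $\mathbf e*\xi$ be the derivative of $\mathbf e\cdot(I+\tau\xi)$ at $\tau=0$. It is bilinear in $(\mathbf e,\xi)$. Put $\mathbf e=\mathbf d\cdot g$ and $\mathbf e_0=\lim\sigma_\mu\mathbf e$.

Suppose $r_g'(0)\xi=0$ with $0\ne\xi\in\mathfrak n$. Then the negative-weight entries of $\mathbf e*\xi$ vanish, so
$$\sigma_\mu(\mathbf e*\xi)=\sigma_\mu\mathbf e*\sigma_\mu\xi$$
stays bounded as $\mu\to0$. Let $-s<0$ be the lowest weight occurring in $\xi$, and let $\xi_0\neq0$ be the part of $\xi$ of that weight. Multiplying by $\mu^s$ and letting $\mu\to0$ gives $\mathbf e_0*\xi_0=0$.

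Hence $\exp(\tau\xi_0)$ fixes $\mathbf e_0$ for all real $\tau$. It is a polynomial in $\tau$ because $\xi_0$ is nilpotent, and it is bounded by (6). So $\xi_0=0$, a contradiction.

**Proof of (d).** The pair $(\alpha,\beta)$ solves the following linear system:

- $\beta_k=\alpha_i+\alpha_j$ for each nonzero entry $(A_k)_{ij}$ of $\mathbf d_*$, where $\beta_0=0$;
- $\beta_k=1$ for each nonzero entry $c_k$ of $\mathbf d_*$.

If $(a,b)$ solves the homogeneous system, then the frames $(0,s^b,s^{-a})$ fix $\mathbf d_*$ for all $s>0$. By (6), $a=0$ and $b=0$. So the solution is unique.

Each matrix $A_k$ of $\mathbf d_*$ with $k\ge1$ is nonzero, so we can eliminate each $\beta_k$ as a sum $\alpha_i+\alpha_j$. This leaves an integer system of rank $n$ for $\alpha$. Its rows have the form $e_i+e_j$ or $e_i+e_j-e_{i'}-e_{j'}$, and so have norm at most $\sqrt8$. Cramer's rule and Hadamard's inequality give a common denominator $\rho\le8^{n/2}$.

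Finally, $\sigma_\mu(\mathbf d\cdot g_*)$ is a polynomial in $s=\mu^{1/\rho}$ and is regular at $s=0$. So $v(\mu)$ and $z(\mu)=x^*+B_*\mu^\beta v(\mu)$ are analytic in $s$. ∎

## 4. The algorithm

Put $\Gamma=5n\chi^2$. Newton steps are computed in square-root form.

**Evaluation at $(x,\mu)$.**

1. Reject if $|x|>2\Gamma$. Compute the Cholesky factorization $S(x)=T^TT$, and reject if it fails. Compute $W=T^{-1}$ column by column by back substitution. Reject if $\|W\|_F^2>2\Gamma/\mu$.
2. Form the matrix $M$ with columns $\operatorname{vec}(W^TA_kW)$, and the vector $b$ with $b_k=c_k/\mu-\operatorname{tr}(W^TA_kW)$. Compute the triangular factor $R$ of $M$ by Householder QR.
3. Solve $R^Ty=b$ and $Rh=y$. Return the decrement $|y|$ and the Newton iterate $x-h$.

**Algorithm Q.** Start from $(x,\mu)=(0,1)$ and repeat the following while $\mu>\varepsilon$. Steps 1–4 are attempted only if $\mu\le1/2$, and are abandoned if any operation in them is undefined.

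1. *Frame.* Evaluate at $(x,\mu)$. Gaussian elimination with complete pivoting gives $\Pi_1R\Pi_2=L\Lambda U$, with $L,U$ unit triangular and $\Lambda$ diagonal. Put $B=\Pi_2U^{-1}$. Reorder its columns together with the pivots so that $|\Lambda_k|$ is nondecreasing. In the same way obtain $Q$ and pivots $\Lambda_i'$ from $T$, with $|\Lambda_i'|$ nonincreasing. Put $g=(x,B,Q)$.
2. *Weights.* Let $\beta_k$ be a fraction in $[0,1]$ of least denominator within $|\log\mu|^{-1/2}$ of $-\log|\Lambda_k|/\log\mu$. Obtain $\alpha_i$ in the same way from $\log|\Lambda_i'|/\log\mu$. Abandon the attempt unless such fractions exist with denominators at most $3^n$.
3. *Refinement.* Starting from $\xi=0$, take $2n+2$ Gauss–Newton steps $\xi\leftarrow\xi-r_g'(\xi)^\dagger r_g(\xi)$, using QR. Put $(\bar x,\bar B,\bar Q)=g(I+\xi)$.
4. *Predictor.* Put $\mu'=\max\{\mu^2,\varepsilon\}$ and
$$x'=\bar x+\bar B\,(\mu'/\mu)^\beta\,\bar B^{-1}(x-\bar x). \tag{7}$$
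Accept if the evaluation at $(x',\mu')$ returns a decrement of at most $0.09$.
5. *Safeguard.* If no point was accepted, put $x'=x$ and $\mu'=\max\{\mu/(1+\frac1{25\sqrt n}),\varepsilon\}$.
6. *Corrector.* Replace $x$ by the Newton iterate at $(x',\mu')$, and replace $\mu$ by $\mu'$.

Step 2 is done with continued fractions. The signs of the weights are then found exactly, using integers of $O(n)$ bits. Every step takes $n^{O(1)}$ operations.

We analyse the algorithm in floating point. Exact arithmetic is the case $u=0$.

## 5. Global analysis

**Lemma 3.** There is $\kappa=(n\chi)^{O(1)}$ such that the following holds for $\kappa u\le\mu\le1$.

(i) If $x$ is strictly feasible and $\lambda_\mu(x)\le1/10$, the evaluation does not reject.

(ii) If the evaluation does not reject, then $S(x)\succ0$, and $T^TT$ and $R^TR$ are within a factor $2$ of $S(x)$ and $H(x)$. The errors in the decrement and in the Newton iterate, the latter measured in $\|\cdot\|_x$, are at most $(1+\lambda_\mu(x))/1000$.

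*Proof.* Here $O_*$ hides factors $(n\chi)^{O(1)}$, and $\omega=u/\mu\le1/\kappa$. Write $S=S(x)$ and $H=H(x)$. We use the standard backward error bounds for substitution, Cholesky and Householder QR [8, Chapters 8, 10, 19]. Since $\lambda_1(0)\le1/20$, we have $|c|=O_*(1)$.

(i) Lemma 1, (F1) and (F3) give $\|x\|_0\le5n$, so $|x|\le\Gamma$. From (3) with $y=0$ we get $\operatorname{tr}S^{-1}\le4n\chi/\mu\le\Gamma/\mu$. So for large $\kappa$ the Cholesky factorization succeeds. Whenever it succeeds,
$$T^TT=S+O_*(u),\qquad TW=I+O_*(u\|W\|). \tag{8}$$
These relations give $\|W\|_F^2=(1+O_*(\omega))\operatorname{tr}S^{-1}$, so the last test is passed.

(ii) We have $\|S\|=O_*(1)$ and $\|W\|^2=O_*(1/\mu)$. By (8), $W^TSW=I+O_*(\omega)$. So $S\succ0$, and $S^{1/2}W$ is within $O_*(\omega)$ of an orthogonal matrix. Consequently, for all $v$,
$$\|W^T(\mathcal Av)W\|_F=(1+O_*(\omega))\|v\|_x,$$
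$$\operatorname{tr}(W^T(\mathcal Av)W)=\operatorname{tr}(S^{-1}\mathcal Av)+O_*(\omega)\|v\|_x .$$
Moreover, $\|H^{-1/2}\|=O_*(1)$ and $\|H^{1/2}\|=O_*(1/\mu)$.

The rounding errors in $M$ and $b$, including those from rounding the data, have norm $O_*(u/\mu)$. So do the backward errors in $M$ from the QR factorization and in $R$ from the two substitutions.

It follows that $RH^{-1/2}=V+O_*(\omega)$ for an orthogonal $V$. The same holds, with the same $V$, for the two perturbed matrices in the substitutions. Also $H^{-1/2}b=a+O_*(\omega)$, where $a=H^{-1/2}\nabla f_\mu(x)$. Hence
$$y=Va+O_*(\omega)(1+|a|),\qquad H^{1/2}h=a+O_*(\omega)(1+|a|).$$
The final subtraction has error $O_*(u)(1+|a|)$, whose local norm is $O_*(\omega)(1+|a|)$. Since $|a|=\lambda_\mu(x)$, a large enough $\kappa$ gives the claim. ∎

**Proof of Theorems 1(a) and 2(a).** Suppose $\lambda_\mu(x)\le1/20$. An accepted point has $\lambda_{\mu'}(x')<1/10$ by Lemma 3. The safeguard gives $\lambda_{\mu'}(x')\le0.092+O(\sqrt n\,u)<1/10$ by (F4).

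The exact Newton iterate then has decrement at most $1/81$. By Lemma 3 and (F1), the computed one has decrement at most $1/20$. The gap estimates follow from Section 2. Every iteration except possibly the last divides $\mu$ by at least $1+\frac1{26\sqrt n}$. ∎

## 6. Local analysis

We prove Theorems 1(b) and 2(b). Constants may now depend on the instance and on $\chi$, but not on $x,\mu,\varepsilon,u$. We assume that $\mu$ and $u/\varepsilon$ are sufficiently small, and that $\mu>\varepsilon$ and $\lambda_\mu(x)\le1/20$. Then $H(x)\asymp H(z(\mu))$ and $S(x)\asymp S(z(\mu))$. Let $\alpha,\beta,g_*,\rho$ be as in Theorem 3.

**The weights are found exactly.** Under complete pivoting the entries of $L$ and $U$ have modulus at most $1$. So $L^{\pm1}$ and $B^{\pm1}$ are bounded. The backward error of the elimination is $O(u\|R\|)=O(u/\mu)$ [8, Chapter 9], and $B$ is computed with error $O(u)$. Before reordering, therefore,
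$$RB=\Pi_1^TL\Lambda+O(u/\mu).$$
The least singular value of $RB$ is bounded below, so $B^TH(x)B\asymp\Lambda^2$.

Likewise $Q^{\pm1}$ is bounded and $Q^TS(x)Q\asymp\Lambda'^2$. Here the error is $O(u)$ and the least singular value is at least $\sqrt\mu/C$.

By the min–max principle and Theorem 3(a), the sorted pivots satisfy $|\Lambda_k|\asymp\mu^{-\beta_k}$ and $|\Lambda_i'|\asymp\mu^{\alpha_i}$. Thus
$$B^TH(x)B\asymp\mu^{-2\beta},\qquad Q^TS(x)Q\asymp\mu^{2\alpha}. \tag{9}$$
The estimates in Step 2 have error $O(1/|\log\mu|+u)$, which is $o(|\log\mu|^{-1/2})$ since $u\le\mu$. Distinct fractions with denominators at most $\rho$ differ by at least $\rho^{-2}$. So Step 2 returns the true $\alpha$ and $\beta$.

**The system $r_g$ has a nearby regular zero.** Put $h=g_*^{-1}g$. Then $h^{\pm1}$ is bounded. The three components of $\sigma_\mu h$ are
$$\mu^{-\beta}B_*^{-1}(x-x^*),\qquad (B_*\mu^\beta)^{-1}B\mu^\beta,\qquad (Q_*\mu^{-\alpha})^{-1}Q\mu^{-\alpha}.$$
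They are bounded by Lemma 1, Theorem 3(a) and (9). Let $\pi$ be the coordinate projection onto $\mathfrak n$. Negative weights are at most $-1/\rho$, so $\pi(h)=O(\mu^{1/\rho})$. In particular, $h'=h-\pi(h)$ lies in a fixed compact subset of $\mathcal P$.

The linear map $\xi\mapsto\pi(h'\xi)$ on $\mathfrak n$ is injective. Indeed, if the negative-weight entries of $h'\xi$ vanish, then so do those of $\xi=h'^{-1}(h'\xi)$. By compactness this map has a uniformly bounded inverse, and for small $\mu$ so does $\xi\mapsto\pi(h\xi)$.

Solving $\pi(h\xi)=-\pi(h)$ gives $\xi^\circ=O(\mu^{1/\rho})$ with $h(I+\xi^\circ)\in\mathcal P$. The frame
$$g^\circ=(x^\circ,B^\circ,Q^\circ):=g(I+\xi^\circ)$$
therefore lies in a fixed compact set $\mathcal K\subset g_*\mathcal P$. We have
$$r_g(\xi^\circ+\xi)=r_{g^\circ}\big((I+\xi^\circ)^{-1}\xi\big).$$
By Theorem 3(b,c) and compactness of $\mathcal K$, $r_g(\xi^\circ)=0$ and the least singular value of $r_g'(\xi^\circ)$ is bounded below.

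**The refinement converges.** The polynomial map $r_g$ has bounded coefficients. Near $\xi^\circ$, an exact Gauss–Newton step satisfies
$$\xi^+-\xi^\circ=r_g'(\xi)^\dagger\big[r_g(\xi^\circ)-r_g(\xi)-r_g'(\xi)(\xi^\circ-\xi)\big]=O(|\xi-\xi^\circ|^2).$$
These least-squares problems have bounded data and are uniformly well conditioned, so rounding adds $O(u)$.

The errors thus obey $e_{i+1}\le\max\{Ce_i^2,Cu\}$ with $e_0=O(\mu^{1/\rho})$. By induction, $e_i\le\max\{(Ce_0)^{2^i}/C,\,Cu\}$. Since $2^{2n+2}\ge4\rho$,
$$(\bar x,\bar B,\bar Q)=g^\circ+O(\mu^4+u). \tag{10}$$

**The point $x^\circ$ is optimal.** Since $g^\circ\in g_*\mathcal P$, we have $x^\circ=x^*+B_*p$, where $p_l=0$ unless $\beta_l=0$. Apply Theorem 3(b) to $\mathbf d\cdot g_*$. If $\beta_l=0$, its cost entry $c_l$ vanishes. Its matrix $A_l$ vanishes outside the block $\{\alpha_i=\alpha_j=0\}$, and this includes $l=0$.

So $c^Tx^\circ=c^Tx^*$, and $Q_*^TS(x^\circ)Q_*$ is supported on that block. On the block it is positive definite, because $x^\circ=x+O(\mu^{1/\rho})$ and $Q_*^TS(x)Q_*\asymp\mu^{2\alpha}$. Thus $x^\circ\in\mathcal X^*$, and (10) gives the forward error bound.

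**The predictor is accepted.** Put $v=\mu^{-\beta}(B^\circ)^{-1}(x-x^\circ)$ and $x''=x^\circ+B^\circ\mu'^\beta v$. By (5),
$$\lambda_\mu(x)=\lambda(\sigma_\mu(\mathbf d\cdot g^\circ),v),\qquad \lambda_{\mu'}(x'')=\lambda(\sigma_{\mu'}(\mathbf d\cdot g^\circ),v).$$
Both data are within $O(\mu^{1/\rho})$ of the weight-zero part of $\mathbf d\cdot g^\circ$. As $g^\circ$ ranges over $\mathcal K$, these weight-zero parts form a compact set of regular data. Let $\mathcal E$ be a compact neighbourhood of that set consisting of regular data.

By (F1) and (F3), the pairs $(\mathbf e,v)$ with $\mathbf e\in\mathcal E$ and $\lambda(\mathbf e,v)\le1/20$ lie in a compact subset of the open set on which $\lambda$ is defined. By uniform continuity, $x''$ is strictly feasible and $\lambda_{\mu'}(x'')\le0.06$ for small $\mu$.

Now $x''$ is formula (7) with $g^\circ$ in place of the computed frame, and $\|(\mu'/\mu)^\beta\|\le1$. So (10) gives $|x'-x''|=O(\mu^4+u)$, rounding included. By Lemma 1,
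$$\|x'-x''\|_{x''}=O\big((\mu^4+u)/\mu'\big)=O(\mu^2+u/\varepsilon).$$
By (F1), $\lambda_{\mu'}(x')\le0.08$, and by Lemma 3 the point is accepted. This proves Theorems 1 and 2. ∎

## 7. General barriers

Return to the setting of Section 2, in exact arithmetic, with a starting point satisfying $\lambda_1\le1/20$. A *query* at $x$ either reports $x\notin\mathcal D$, or returns $\nabla F(x)$ and the Cholesky factor $R(x)$ of $H(x)=R(x)^TR(x)$.

**Theorem 4.** Algorithm T below has iterates with $\operatorname{gap}(x_t)\asymp\mu_t$, and the following properties.

**(a)** Each iteration at least halves $\mu$. The first $t$ iterations use $O\big(t(\sqrt\nu+\log\log(m+2))\big)$ queries.

**(b)** If $\nabla F$ is definable in an o-minimal expansion of the real field, then $\mu_{t+1}/\mu_t\to0$, and the first $t$ iterations use at most $10t+O(1)$ queries.

**(c)** If $F=-\log P$ for a polynomial $P$ of degree $\delta$, then for $\varepsilon\le1/4$ the algorithm reaches $\mu\le\varepsilon$ within $(2m\nu\delta)^{O(m)}\log\log(1/\varepsilon)$ queries. This bound is independent of $c$ and of the coefficients of $P$.

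The real exponential field is o-minimal (Wilkie; see [6]). So (b) covers the standard barriers for hyperbolicity, exponential, power and relative entropy cones. The central path need not have a Puiseux expansion.

### 7.1 Algorithm T

Let $\Phi(x)$ be the affine map $w\mapsto x+R(x)^{-1}w$, viewed as an $(m+1)\times(m+1)$ matrix. *Level* $j$ means $\mu=2^{-j}$. Put $\eta=c_0/(m\nu)$, where $c_0$ is a small absolute constant.

The state is $(j,N,x,y)$, with $N$ a power of two. The invariant is that $x$ and $y$ have decrements at most $(2\eta2^{-N})^8$ at levels $j$ and $j+1$ respectively.

By (F3) and (F4), short steps followed by centering advance one level, and reach decrement $\eta^8$, in $O(\sqrt\nu+\log\log(1/\eta))$ queries. Use this to initialize with $j=0$ and $N=1$. One iteration is as follows.

1. Put $G=\Phi(x)^{-1}\Phi(y)$. For $N'=2N,N,N/2,\dots,1$, compute by repeated squaring
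$$x'=\Phi(x)G^{N'}(0),\qquad y'=\Phi(y)G^{N'}(0).$$
2. Accept the first $N'$ for which $x',y'\in\mathcal D$ have decrements at most $\eta2^{-N'}$ at levels $j+N'$ and $j+N'+1$. Apply three Newton steps to each point.
3. If no trial is accepted, put $N'=1$ and $x'=y$, and obtain $y'$ by short steps and centering.

The new state is $(j+N',N',x',y')$. The invariant holds by (F3). Write $j_t$ for the level at iteration $t$, and $N_t=j_{t+1}-j_t$.

### 7.2 Proof of Theorem 4

Put $z_j=z(2^{-j})$, $\Phi_j=\Phi(z_j)$ and $G_j=\Phi_j^{-1}\Phi_{j+1}$. By Lemma 1,
$$\|\Phi(z(\mu))^{-1}\Phi(z(\mu'))\|\le K:=6\nu\qquad(\mu'\le\mu). \tag{11}$$
In particular, every product of consecutive $G_j$ has norm at most $K$. Call $N'$ *safe at $j$* if
$$\|G_{j+i}-G_j\|\le\zeta:=\eta^88^{-N'}\qquad(0\le i\le N').$$

**Lemma 4.** A safe trial $N'\le2N$ passes the acceptance test.

*Proof.* Constants here are absolute. The invariant gives $\|x-z_j\|_{z_j}=O(\zeta)$. So $R(x)R(z_j)^{-1}$ is the Cholesky factor of $I+E$, where $\|E\|=O(\zeta)$.

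Let $U_s$ be the Cholesky factor of $I+sE$. The triangular matrix $X=\dot U_sU_s^{-1}$ satisfies $X+X^T=U_s^{-T}EU_s^{-1}$, so $\|U_1-I\|=O(\|E\|_F)$. Therefore $\Phi_j^{-1}\Phi(x)=I+O(\sqrt m\,\zeta)$, and likewise for $\Phi_{j+1}^{-1}\Phi(y)$.

Hence $\|G-G_{j+i}\|\le\tau=O(\nu\sqrt m\,\zeta)$ for $0\le i\le N'$. Expand $G^{N'}$ in the differences $G-G_{j+i}$. By (11), a term with $k$ differences has norm at most $K^{k+1}\tau^k$. For $l\in\{j,j+1\}$ this gives
$$\|G^{N'}-\Phi_l^{-1}\Phi_{l+N'}\|\le K\big((1+K\tau)^{N'}-1\big)=O(\nu^3\sqrt m\,N'\zeta).$$
So $\|x'-z_{j+N'}\|_{z_j}=O(\nu^3\sqrt m\,N'\zeta)$.

By Lemma 1, the norm at $z_{j+N'}$ is at most $5\nu2^{N'}$ times larger, and so is $O(c_0^7)\eta2^{-N'}$. The same argument applies to $y'$. Now use (F1) and take $c_0$ small. ∎

**Proof of (a) and (b).** The length $N$ at most doubles in one iteration, and each rejection halves the trial length. So the first $t$ iterations contain at most $t$ rejected trials, plus one for each use of Step 3. A rejected trial costs at most two queries. An accepted trial costs eight, including its correction. This proves (a).

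Under the hypothesis of (b), the map $\mu\mapsto\Phi(z(\mu))^{-1}\Phi(z(\mu/2))$ is definable. It is bounded by (11), so it has a limit as $\mu\to0$ by the monotonicity theorem [6]. Hence each fixed $N'$ is safe at all large $j$. By Lemma 4, Step 3 is used only finitely often, and $N_t\to\infty$.

**Proof of (c).** Let $\varphi(\mu)$ be a nonconstant entry of $K^{-1}\Phi(z(\mu))^{-1}\Phi(z(\mu/2))$. It is analytic on $(0,\infty)$, and $|\varphi|\le1$.

*Degree.* Write $R$ as the square root of a diagonal matrix times a unit triangular matrix, both rational in $H$. Then $\varphi^2$ is a rational function, of degree $(2m\delta)^{O(1)}$, of $x=z(\mu)$ and $y=z(\mu/2)$. These points satisfy
$$\mu\nabla P(x)=P(x)c,\qquad \mu\nabla P(y)=2P(y)c,$$
with $P\ne0$ and $\nabla^2(-\log|P|)\succ0$ at both.

For fixed $\mu>0$, all solutions of these conditions are nonsingular, so there are finitely many. Eliminating $x,y$ thus leaves a plane set with empty interior that contains the graph of $\varphi$. By quantifier elimination [3, Theorem 14.16], this set is described by polynomials of degree at most $\Delta=(2m\delta)^{O(m)}$. At each of its points one of these nonzero polynomials vanishes. By analyticity, $\Psi(\mu,\varphi(\mu))\equiv0$ for some irreducible $\Psi$ of degree at most $\Delta$.

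*Variation.* Let $Z$ consist of the nonzero complex $\mu$ at which the leading coefficient or discriminant of $\Psi(\mu,\cdot)$, or one of $\Psi(\mu,\pm2)$, vanishes. Then $|Z|=O(\Delta^2)$.

Suppose the annulus $e^{-\ell}<|\mu|/\mu_1<e^\ell$ misses $Z$. Then $\psi(s)=\varphi(\mu_1e^s)$ continues analytically to the strip $|\operatorname{Re}s|<\ell$. There it omits $\pm2$ and has period $2\pi iq$ for some integer $1\le q\le\Delta$.

Schottky's theorem says that a holomorphic function on a disc that omits $\pm2$, and has modulus at most $1$ at the centre, is bounded by an absolute constant on the disc of half the radius. Apply it to discs of radius $2\pi\Delta$ with real centres. With periodicity, this gives $\psi=O(1)$ on $|\operatorname{Re}s|\le\ell-2\pi\Delta$.

Cauchy's estimates for the Laurent series of $\psi$ in $e^{s/q}$ now give
$$|\psi(s)-\psi(0)|=O(e^{-\ell/(2\Delta)})\qquad(s\text{ real},\ |s|\le\ell/2).$$
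For $\ell\le20\Delta$ this bound is trivial.

Let $\Sigma$ consist of $0$ and the numbers $-\log_2|\mu|$, $\mu\in Z$, over all entries. Put $d(j)=\operatorname{dist}(j,\Sigma)$. Then $|\Sigma|=O(m^2\Delta^2)$, and
$$\|G_{j+i}-G_j\|=O\big(m\nu\,2^{-d(j)/(2\Delta)}\big)\qquad(0\le i\le d(j)/2).$$

*Counting.* Put $\gamma=1/(C\Delta\log(1/\eta))$, with $C$ a large absolute constant. If $\gamma d(j)\ge1$, the last estimate shows that every $N'\le2\gamma d(j)$ is safe at $j$.

We claim that $N_t\ge\gamma d(j_t)$ for all $t$. This is clear if $\gamma d(j_t)\le1$, which includes $t=0$. Otherwise, by induction,
$$\gamma d(j_t)\le\gamma d(j_{t-1})+\gamma N_{t-1}\le2N_{t-1}.$$
So the least power of two that is at least $\gamma d(j_t)$ is among the trial lengths. It is safe, and Lemma 4 proves the claim.

Cut $[0,\infty)$ at the points of $\Sigma$ and at the midpoints between consecutive ones. Within each piece, $d(j_t)$ either grows by a factor of at least $1+\gamma$ per iteration, or shrinks by a factor of at most $1-\gamma$. Also $N_t\ge1$ and $d(j)\le j$. Level $J\ge2$ is therefore reached within $O(|\Sigma|\gamma^{-1}\log J)$ iterations. Take $J=\log_2(1/\varepsilon)$ and apply (a). ∎
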